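\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\A}{\mathcal A}
\newcommand{\I}{\mathcal I}
\newcommand{\K}{\mathcal K}
\newcommand{\Q}{\mathcal Q}
\newcommand{\V}{\mathcal V}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fb}{\mathfrak b}
\newcommand{\Tk}{T_{\mathrm{kin}}}
\newcommand{\nin}{n_{\mathrm{in}}}

\begin{document}
\title[The ZK equation at the kinetic time]{Wave kinetic theory of the
Zakharov--Kuznetsov equation at the kinetic time, with or without viscosity,
for $d\ge3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
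We derive the three-wave kinetic equation from the Zakharov--Kuznetsov equation
on a large torus of dimension $d\ge3$, with Gaussian initial data, up to a fixed
fraction of the kinetic time. The equation is not discretized, truncated or
forced, and the viscosity may be zero. This improves a theorem of X.~Ma, which
justifies the first iterate of the kinetic equation for times $L^{-\varepsilon}\Tk$
and requires viscosity.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

The subject of this paper is the statistical behavior of weakly nonlinear
solutions of the Zakharov--Kuznetsov equation
\begin{equation}\tag{ZK}\label{ZK}
\partial_t\psi+\Delta\partial_{x_1}\psi-\nu\Delta\psi
=\lambda\,\partial_{x_1}(\psi^2),\qquad \nu\ge0 .
\end{equation}

\subsection{Wave turbulence theory}
Write $k=(k_x,k_\perp)\in\R\times\R^{d-1}$ and
\[
\Lambda(k)=k_x|k|^2,\qquad \Omega(k,p)=\Lambda(p)+\Lambda(k-p)-\Lambda(k).
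\]
With $H_k=\nabla^2\Lambda(k)$ and $u=p-k/2$ we have
\begin{equation}\label{euler}
g:=\nabla_p\Omega=H_ku,\qquad \Omega=\tfrac12\,u\cdot g-\tfrac34\Lambda(k).
\end{equation}
Wave turbulence theory \cite{Naz} predicts that the variance of the Fourier
coefficients of $\psi$ follows the wave kinetic equation
\begin{equation}\tag{WKE}\label{WKE}
\begin{gathered}
\partial_tn=-2\nu|k|^2n+\Tk^{-1}\K(n,n),\qquad n(0)=\nin,\\
\K(f,h)(k)=k_x\int_{\R^d}\big[k_xf(p)h(k-p)-2(k_x-p_x)f(p)h(k)\big]
\delta(\Omega(k,p))\,dp .
\end{gathered}
\end{equation}
By \eqref{euler}, the integral is over a smooth hypersurface when $k_x\ne0$. We
set $\K=0$ when $k_x=0$. For $t\ll\Tk$ only the first iterate of \eqref{WKE} is
visible, so the nonlinear equation can be tested only at $t\sim\Tk$.

\subsection{The setting}
We pose \eqref{ZK} on $(\R/2\pi L\Z)^d$ and write
$\psi=L^{-d}\sum_{k\in\Z^d_L}\psi_ke^{ik\cdot x}$, where $\Z_L^d=L^{-1}\Z^d$.
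The initial data are
\[
\psi_k(0)=\xi_k=\sqrt{\nin(k)}\,\eta_k .
\]
Here $\nin\in C_0^\infty(\R^d)$ is even and nonnegative, and the $\eta_k$ are
centered and jointly Gaussian, with $\eta_{-k}=\overline{\eta_k}$ and
$\E\,\eta_k\overline{\eta_{k'}}=\mathbf 1_{k=k'}$. We put
\[
\alpha=\lambda L^{-d/2},\qquad \Tk=(4\pi\alpha^2)^{-1}.
\]
(The constant $4\pi$, written as $8\pi$ in \cite{Ma}, is computed in Section
\ref{sec.limit}.) Finally, let
$\|f\|_\sigma=\sup_k e^{\sigma|k|}\langle k\rangle^{d+1}|f(k)|$.

\subsection{Statement of the result}

\begin{thm}\label{main}
Let $d\ge3$ and $\bar\nu\ge0$. There is $\delta=\delta(d,\nin,\bar\nu)>0$ with the
following property. Fix $\varepsilon,\kappa_0>0$ and $M\ge10$, and suppose that
\begin{equation}\label{hyp}
\alpha^{-1}\le L^{1/2},\qquad
L^\varepsilon\le T\le\min(L^{1-\varepsilon},\delta\Tk),\qquad
0\le\nu\le\bar\nu/T .
\end{equation}
\begin{enumerate}
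\item \eqref{WKE} has a unique solution on $[0,T]$ with $\sup_t\|n(t)\|_{3/2}<\infty$.
\item For large $L$ there is an event $\mathcal E$, of probability at least
$1-L^{-M}$, on which \eqref{ZK} has a smooth solution on $[0,T]$.
\item The error $\mathrm{Err}(t,k)=\E\big[\mathbf 1_{\mathcal E}|\psi_k(t)|^2\big]-n(t,k)$
satisfies
\[
\sup_{0\le t\le T}\Big(\sup_{k\in\Z^d_L,\ |k_x|\ge\kappa_0}|\mathrm{Err}(t,k)|
+L^{-d}\sum_{k\in\Z_L^d}|\mathrm{Err}(t,k)|\Big)=o\Big(\frac T{\Tk}\Big)
\]
as $L\to\infty$, uniformly in $\alpha,T,\nu$ satisfying \eqref{hyp}.
\end{enumerate}
\end{thm}

\begin{rem}
If $\alpha=L^{-\gamma}$ with $0<\gamma<\frac12$, and $\nu=\nu_0\alpha^2$ with
$\nu_0\ge0$, we may take $T=\delta\Tk$. The theorem then gives the full nonlinear
equation \eqref{WKE} on the kinetic time scale. This includes the inviscid case
$\nu=0$ in the physical dimension $d=3$.
\end{rem}

\begin{rem}
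The theorem of Ma \cite[Theorem 1.1]{Ma} assumes $\alpha^{-1}\le L^{1/2}$,
$T=L^{-\varepsilon}\alpha^{-2}$ and $\nu T\ge c>0$, with constants that depend on
$\nu T$. This regime is contained in \eqref{hyp}. We remove the loss
$L^{-\varepsilon}$ and the lower bound on $\nu$. We also remove the restriction to
an inertial range and the accompanying error, of relative size $\epsilon_1$, which
does not tend to zero with $1/L$. On the other hand, we give no rate of
convergence, and near the plane $k_x=0$ our estimate holds in $\ell^1$ only.
\end{rem}

\begin{rem}
One expects the conclusion to hold on the whole lifespan of \eqref{WKE}, and for a
range of times $T\ge L$. We prove neither statement, and we do not treat $d=2$.
\end{rem}

\subsection{Outline of the argument}
We expand the solution to order $(\log L)^2$. As in \cite{Ma}, the multiplier
$k_x$ in the nonlinearity shows that a Feynman diagram with $2n$ vertices is at
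most $(\alpha^2T)^n(\log L)^{Cn}$. There are three obstacles at the kinetic time:
the logarithms, the factorial number of diagrams, and the loss of a derivative.

\subsubsection{The logarithms}
We remove them for every diagram, without examining its shape. Once some
coordinates of all momenta are frozen, the phase is a sum of functions of disjoint
groups of variables. The time integral is then controlled by the
Hausdorff--Young inequality. For $d\ge4$ there are three groups, and this is
immediate. For $d=3$ there are only two, and the estimate fails at critical
points. However, there is a circle of such splittings. Averaging over it with a
polynomial weight of mean one inserts factors that vanish at the bad points.

\subsubsection{The number of diagrams}
A greedy algorithm assigns to each diagram an index $\Gamma$. Diagrams of small
index are few, and a diagram of index $\Gamma$ gains $T^{-c\Gamma}$, up to
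logarithms. A very unbalanced geometric mean of this bound and the previous one
keeps enough of the gain and none of the logarithms.

\subsubsection{The loss of a derivative}
We use an analytic norm with decreasing radius. The decrease acts as a damping of
rate $|k|/T$. Since fast waves cross the random background quickly, this weak
damping makes the linearized operator small at high frequency.

\subsection{Notation}
We write $\ell=\log L$ and $\rho=\alpha^2T$, so that $L^{-1}\le\rho\le\delta$.
Constants $C,c$ and implicit constants depend only on $d,\nin,\bar\nu$. We take
$L$ large in terms of all fixed parameters. The \emph{Wiener norm} of a function
on a subset of $\R^r$ is the least mass of a measure whose Fourier transform
extends it.

\subsection{Earlier work}
(1) \underline{The cubic Schr\"odinger equation.} Lukkarinen and Spohn \cite{LS}
treated equilibrium correlations, building on Erd\H os and Yau \cite{EY}. Out of
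equilibrium, times below $\Tk$ were reached in \cite{BGHS,CG,DH1}. Deng and Hani
reached $\delta\Tk$ in \cite{DH2,DH3} and the whole lifespan in \cite{DH4}. See
\cite{GH} for damping and forcing. Our overall plan is that of \cite{DH2}: expand
to a growing order, isolate regular diagrams, balance the number of the others
against a gain, and estimate powers of the linearized operator.

(2) \underline{Three-wave equations.} Besides \cite{Ma}, the closest work is that
of Staffilani and Tran \cite{ST}; see also \cite{HRST}. They reach the kinetic
time for a lattice version of \eqref{ZK} with a phase noise, and obtain a kinetic
equation with broadened resonances. Quadratic Schr\"odinger-type equations are
treated below the kinetic time in \cite{ACG,Brun}. From \cite{Ma} we take the
top-down choice of free momenta, which goes back to \cite{LS}, and the use of
$k_x$ against the degeneracy of the resonant surface.

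(3) \underline{Equations that lose derivatives.} Energy estimates are combined
with random expansions, below the kinetic time, in \cite{DIP,Lu}. We use instead
the Cauchy--Kovalevskaya method \cite{Ni}. The change of variables that
symmetrizes the two-dimensional equation is taken from \cite{GrH}.

\section{The series expansion}

\subsection{The approximate solution}
Let $S(t)$ be the multiplier $e^{it\Lambda(k)-\nu t|k|^2}$, and set
\[
\I F(t)=\int_0^tS(t-s)F(s)\,ds,\qquad
\Q(\phi,\phi')_k=i\alpha L^{-d/2}k_x\sum_p\phi_p\phi'_{k-p}.
\]
Then \eqref{ZK} reads $\psi=S\xi+\I\Q(\psi,\psi)$.

We first smooth the data. Let $M_0$ be a large integer. Convolve $\nin$, at scale
$1/T$, with an even, compactly supported kernel of Gevrey order two, which has
integral one and vanishing moments up to order $M_0$. Add
$O_{M_0}(T^{-M_0})$ times a fixed even Gevrey bump to make the result
nonnegative. We obtain an even function $\tilde n\ge0$, supported in a fixed ball
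$|k|\le D$ with $D\ge1$, which tends to $\nin$ in $C^\infty$ and satisfies
\begin{equation}\label{gevrey}
|\tilde n-\nin|\le C_{M_0}T^{-M_0},\qquad
|\partial^J\tilde n|\le(C_{M_0}T|J|^2)^{|J|}\quad(|J|\ge1).
\end{equation}
With $\tilde\xi_k=\sqrt{\tilde n(k)}\,\eta_k$ and $N=\lfloor\ell^2\rfloor$, define
\[
U^{(0)}=S\tilde\xi,\qquad U^{(j)}=\sum_{i+i'=j-1}\I\Q(U^{(i)},U^{(i')}),\qquad
U=\sum_{j\le N}U^{(j)}.
\]
The term $U^{(j)}$ is a sum over binary trees with $j$ branching vertices. It is
supported in $|k|\le D(j+1)$, and $U^{(j)}_0=0$ for $j\ge1$.

\subsection{Estimates for the series}
The next three propositions are proved in Section \ref{sec3}. Throughout,
$\delta$ is small.

\begin{prop}\label{variance}
For $i,j\le N$, $t\le T$ and $k\ne0$,
\[
\big|\E\,U^{(i)}_k(t)\overline{U^{(j)}_k(t)}\big|\le C(C\rho)^{(i+j)/2}(1+|k|^{-1}),
\]
and the left side vanishes if $i+j$ is odd.
\end{prop}

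Let $\Pi$ be the projection on $|k|\le L^{A_1}$, where $A_1\ge1$ is fixed, and put
$\V w=2\Pi\Q(U,w)$ for $w$ in the range of $\Pi$. Let $K_j(t,k;s,k')$ be the kernel
of $(\I\V)^j\I$, and let $\sigma(t)=2-t/T$.

\begin{prop}\label{operator}
For $j\le N$, $0\le s\le t\le T$ and $|k|,|k'|\le L^{A_1}$,
\[
\E\big|e^{\sigma(t)|k|-\sigma(s)|k'|}K_j(t,k;s,k')\big|^2\le L^2\,4^{-j}.
\]
\end{prop}

Define $n^{(0)}(s)=e^{-2\nu Ts|k|^2}\nin$ and
\begin{equation}\label{rec}
n^{(j)}(s)=4\pi\sum_{i+i'=j-1}\int_0^se^{-2\nu T(s-s')|k|^2}
\K\big(n^{(i)}(s'),n^{(i')}(s')\big)\,ds' .
\end{equation}

\begin{prop}\label{limit}
For each fixed $j\ge1$, uniformly in $t\le T$ and $|k_x|\ge\kappa_0$,
\[
\rho^{-j}\sum_{i+i'=2j}\E\,U^{(i)}_k(t)\overline{U^{(i')}_k(t)}-n^{(j)}(t/T,k)
\longrightarrow0 .
\]
\end{prop}

\subsection{Control of the remainder}

\begin{prop}\label{remainder}
If $M_0$ is large enough, then with probability at least $1-L^{-M}$ the equation
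\eqref{ZK} has a smooth solution on $[0,T]$, and
$\sup_{t\le T}\|\psi(t)-U(t)\|_{\ell^2}\le L^{-M}$.
\end{prop}

\begin{proof}
Let $\|w\|_X=\|e^{\sigma(t)|k|}w_k(t)\|_{L^2_t\ell^2_k}$. The exponents
$A_0,A_1,A_2$ below are chosen in this order and do not depend on $M_0$. By
Proposition \ref{variance}, \eqref{gevrey} and Markov's inequality, outside an event
of probability $L^{-M}/2$ we have
\[
\|U^{(j)}\|_X\le L^{A_0}2^{-j}\ \ (j\le N),\qquad
\|e^{2|k|}\tilde\xi\|_{\ell^2}+T^{M_0/2}\|e^{2|k|}(\xi-\tilde\xi)\|_{\ell^2}\le L^{A_0}.
\]
For large $A_0$, Duhamel's formula then gives
$\sup_t\|e^{\sigma(t)|k|}U\|_{\ell^2}\le L^{3A_0}$.

Take $A_1=4A_0+2$. Proposition \ref{operator} bounds the Hilbert--Schmidt norm of
$(\I\V)^j\I$ on $X$ in mean square. Outside another event of probability
$L^{-M}/2$, therefore,
\[
\|(\I\V)^j\I\|_{X\to X}\le L^{A_2}(2/3)^j\ \ (j\le N),\qquad \|\V\|_{X\to X}\le L^{A_2}.
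\]
Hence $\|(\I\V)^{N+1}\|\le\frac12$ and $\|(1-\I\V)^{-1}\|\le L^{3A_2}$.

The function $\psi^1=U+w$ solves the truncated equation
$\psi^1=S\xi+\I\Pi\Q(\psi^1,\psi^1)$ if
\[
w=S(\xi-\tilde\xi)+\sum_{\substack{i,j\le N\\ i+j\ge N}}\I\Q(U^{(i)},U^{(j)})
+\I\V w+\I\Pi\Q(w,w).
\]
The first two terms on the right, with the weight $e^{\sigma(t)|k|}$, are smaller
in $L^\infty_t\ell^2$ than any prescribed power of $1/L$ once $M_0$ is large. The
last term is bounded in the same norm by $L^{A_2}\|w\|_X^2$, if $A_2$ is large. The
contraction principle gives a solution $w\in X$, and the equation then yields
$\sup_t\|e^{|k|}w\|_{\ell^2}\le L^{-M-1}$.

Thus $\psi^1$ solves \eqref{ZK} up to the term $(1-\Pi)\Q(\psi^1,\psi^1)$. Fix an
integer $s>d/2+1$. The $H^s$ norm of this term is at most $L^{A_2}\exp(-L^{A_1})$.
Let $\psi$ be the local smooth solution of \eqref{ZK}, and $v=\psi-\psi^1$. While
$\|v\|_{H^s}\le1$, the classical energy estimate, which holds for all $\nu\ge0$,
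gives
\[
\tfrac d{dt}\|v\|_{H^s}\le L^{4A_0}\|v\|_{H^s}+L^{A_2}\exp(-L^{A_1}),\qquad v(0)=0 .
\]
Since $TL^{4A_0}\le L^{A_1-1}$, we obtain $\|v\|_{H^s}\le e^{-L}$. So $\psi$ extends
smoothly to $[0,T]$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
Part (1) is Lemma \ref{kinetic}, which also gives $n(t)=\sum_j\rho^jn^{(j)}(t/T)$
with $|n^{(j)}|\le C^{j+1}e^{-|k|}$. Part (2) is Proposition \ref{remainder}.

A Gaussian polynomial $P$ of degree $r$ satisfies
$\|P\|_{L^4}\le3^{r/2}\|P\|_{L^2}$ \cite[Chapter V]{Ja}. With Proposition
\ref{variance}, this gives $\|U_k\|_{L^4}^2\le CL$. Proposition \ref{remainder} now
allows us to replace $\E[\mathbf 1_{\mathcal E}|\psi_k|^2]$ by $\E|U_k|^2$, with an
error $o(\rho)$ in both norms of part (3).

Expand $\E|U_k|^2-n$ in powers of $\rho$. The term of order zero is $o(\rho)$ by
\eqref{gevrey}. The term of order $j\ge1$ vanishes at $k=0$, is supported in
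$|k|\le Cj$, and is at most $(C\rho)^j(1+|k|^{-1})$. By Proposition \ref{limit} it is
$o(\rho^j)$ on $|k_x|\ge\kappa_0$. Dominated convergence in $j$ gives the bound on
the supremum. The bound on the sum follows by letting $\kappa_0\to0$, because
$|k|^{-1}$ is locally integrable. \qed

\section{Diagram estimates and convergence}\label{sec3}

\subsection{Diagrams and Wick's theorem}\label{sec.diag}
A \emph{diagram} $G$ consists of $m\ge2$ binary trees and a pairing of their leaves
that connects all the trees. Let $V$ be the total number of branching vertices. We
regard $G$ as a graph by gluing paired leaves and attaching the $m$ root edges to
an extra vertex $\infty$. The edge above a branching vertex is a
\emph{propagator}. The other edges are \emph{covariance edges}.

Edges carry momenta, which are conserved at the vertices. When the root momenta
are given, with sum zero, there remain $n=(V-m+2)/2$ free momenta. A vertex $v$
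has a time $t_v$, the momentum $k_v$ of the edge above it, and the phase
$\Omega_v=\Omega(k_v,p)$, where $p$ is the momentum of either child. Each root has
an observation time in $[0,T]$. Let $\mathcal D$ be the set of nonnegative times
that increase towards the roots, up to the observation times. Put
\begin{equation}\label{amp}
\A_G=\alpha^V\int_{\mathcal D}\int_{\R^{dn}}\prod_v ik_{v,x}e^{it_v\Omega_v}
\prod_ee^{-\nu\tau_e|k_e|^2}\prod_{e\ \mathrm{cov.}}\tilde n(k_e)\,dp\,dt .
\end{equation}
Here $\tau_e$ is the difference of the times at the ends of $e$ for a propagator,
and their sum for a covariance edge.

By Wick's theorem, a joint cumulant of $m$ profiles
$e^{-it\Lambda(k)}U^{(j)}_k(t)$ equals $L^{-d(m-2)/2}\sum_G\A^L_G$. The sum runs
over diagrams whose trees have the given orders, and $\A_G^L$ is \eqref{amp} with
$\int dp$ replaced by $L^{-dn}\sum_p$. A bridge of $G$ is a propagator of momentum
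zero, so diagrams with a bridge vanish and are discarded. We need two variants.
\begin{itemize}
\item In a \emph{modulated} diagram, for some roots the damping factor of the root
edge is replaced by $e^{i\mu t_v}$, where $v$ is the top vertex and $\mu$ is real.
\item In a \emph{marked} diagram $m=2$, both observation times equal $t$, and one
covariance edge joining the two trees is marked. On it $\tilde n$ is replaced by a
fixed nonnegative Gevrey bump, equal to one at its center $k_0$, where
$|k_0|\le\ell^C$. The times on the two \emph{marked paths}, from this edge to the
roots, are at least $s$, and $\tau_e$ on the marked edge is counted from time $s$.
\end{itemize}
We set $E=e^{2|k_0|(t-s)/T}$ for marked diagrams and $E=1$ otherwise. We always
assume $1\le V\le\ell^5$, the case $V=0$ being trivial. Then $m\le V+2$, and all
momenta are at most $\ell^C$. The natural size of $\A_G$ is
\[
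\fb=\alpha^VT^{V-n}=\rho^{V/2}\,T^{(m-2)/2}.
\]

We may replace $\A^L_G$ by $\A_G$. Indeed, by \eqref{gevrey} and Cauchy's estimate,
$J=\lceil\ell^8\rceil$ derivatives of the integrand in one momentum coordinate cost
at most $(T\ell^C)^J$. Poisson summation and $T\le L^{1-\varepsilon}$ give
$|\A_G^L-\A_G|\le e^{-\ell^7}$. This is negligible, since there are at most
$e^{\ell^6}$ diagrams and $\fb\ge e^{-\ell^6}$.

\subsubsection*{Pivots}
Let $N_v$ be the number of leaves below $v$. Put $\tilde N_v=N_v+|k_0|$ on the
marked paths and $\tilde N_v=N_v$ elsewhere, so that $|k_v|\lesssim\tilde N_v$. The
\emph{small child} of $v$ is the child with fewer leaves, except that on a marked
path it is the unmarked child. Let $s_v$ be its number of leaves. Its momentum is
at most $Ds_v$.

Go through the vertices in an order in which parents precede children. On reaching
$v$, the momentum $k_v$ is determined by the root momenta and the coordinates chosen
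so far. If the momenta of its children are not, call $v$ a \emph{pivot} and take the
momentum of its small child as a new coordinate. This produces $n$ pivots, indexed by
$j$, and coordinates $p_j$ in which all momenta have integer coefficients. The
momentum $k_j$ depends only on earlier coordinates. We write
$\Omega_j=\Omega(k_j,p_j)$, and $g_j,u_j$ as in \eqref{euler}.

\begin{lem}\label{trees}
We have $\prod_vs_v\le C^V$. If $W$ is a set of vertices and $\mathrm{vol}_W$ is the
volume of the projection of $\mathcal D$ on their times, then
$\mathrm{vol}_W\prod_{w\in W}\tilde N_w\le C^VT^{|W|}E$.
\end{lem}

\begin{proof}
Off the marked paths, the small subtrees with $s_v\in[2^i,2^{i+1})$ are disjoint, so
there are $O(2^{-i}V)$ of them. The small subtrees along the marked paths are also
disjoint. This proves the first claim.

Let $M_w$ be the number of elements of $W$ at or below $w$. Then
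$\mathrm{vol}_W\le T^{|W|}/\prod M_w$. The highest vertices with $N_w>rM_w$ have
disjoint subtrees, so at most $CV/r$ vertices of $W$ satisfy this inequality.
Integrating against $dr/r$ over $r\ge1$ gives $\prod(N_w/M_w)\le C^V$. This settles
the unmarked case.

In the marked case, expand the product according to the set $W'$ of vertices that
contribute $|k_0|$, and apply the previous bound to $W\setminus W'$. If $i$ vertices
of $W'$ lie on one marked path, they contribute
$(|k_0|(t-s))^i/i!\le T^iE^{1/2}$.
\end{proof}

\subsection{The structure and the number of diagrams}
We view each edge momentum as a linear form on the space of all conserved flows,
the root momenta being variables too.

A \emph{skeleton} is a connected cubic graph with at least two legs in which every
nonempty proper set of vertices has at least three boundary edges. A minimal set of
vertices of $G-\infty$ with two boundary edges is a skeleton with two legs. Replace
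it by an edge and repeat. We end with a skeleton with $m$ legs if $m\ge3$, and with a
single edge if $m=2$. Thus $G$ is built by inserting a sequence of two-legged
skeleta in each edge, then in each inner edge of those, and so on. The edges of $G$
into which one edge is divided by its insertions form a \emph{line}.

The edges of a line carry the same momentum, and different lines carry nonzero,
non-proportional forms. Every insertion must be entered by a propagator. Hence:
\begin{equation}\label{line}
\parbox{.86\textwidth}{a line has at least as many propagators as insertions, and its
propagators form at most two descending chains, one from each end.}
\end{equation}
The skeleton with two vertices joined by a double edge is the \emph{bubble}. A
diagram with $m=2$ is \emph{regular} if all its skeleta are bubbles.

\begin{lem}\label{rank}
(a) In a connected graph, $r$ edges with nonzero, pairwise non-proportional forms
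have rank at least $r/3$.

(b) Attach numbers $\kappa_\fl\le1$ to some lines of $G$. There are disjoint subsets
$F,F'$ of these lines, with $|F'|<m$, such that
$\prod_{F\cup F'}\kappa_\fl\le\prod\kappa_\fl^{1/3}$ and the forms in $F$ are
independent modulo the root momenta. Moreover, there are independent integer forms
$f_\fl$, $\fl\in F'$, in the root momenta such that
$|f_\fl|\lesssim V\kappa_\fl$ whenever $|k_{\fl'}|\lesssim\kappa_{\fl'}$ for all the
given lines $\fl'$.
\end{lem}

\begin{proof}
(a) Contract all other edges. The rank is $r-r'+1$, where $r'$ is the number of
remaining vertices. If $r'>1$, all degrees are at least three, so $r'\le2r/3$.

(b) Order the lines by increasing $\kappa_\fl$ and select a basis $F\cup F'$
greedily. By (a), at least a third of every initial segment is selected. This gives
the inequality. Put a selected line in $F'$ if it depends, modulo the root momenta,
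on earlier lines of $F$. A minimal dependence comes from a cut and has coefficients
$\pm1$. It defines $f_\fl$.
\end{proof}

\subsubsection*{The cutting algorithm}
Let $K$ be a skeleton with $m_K$ legs. Delete its legs and bridges; their momenta
are determined by those of the legs. Apart from isolated vertices, there remain
bridgeless connected graphs, which we call \emph{components}. A vertex $v$ of degree
two in a component is \emph{open}. Let $r_v$ be the momentum entering it through its
deleted edge. Initially there are $O(m_K)$ open vertices, since there are fewer than
$m_K$ bridges. If $m_K=2$, we declare the two open vertices to be \emph{twins} and
call one of them the \emph{exit}.

In one \emph{step} we choose a component $B$ and an open vertex of $B$. We delete one
of its edges, together with all edges that form a two-edge cut of $B$ with that edge.
Up to sign and earlier momenta, the deleted edges carry one new free momentum. The
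component falls into a cyclic sequence of pieces. Of these, $h\ge1$ are single open
vertices, which we say are \emph{consumed}, and $b\ge0$ are new components. The two
ends of each new component become open and are declared twins.

The choice is made as follows. If $B$ has two adjacent open vertices $v,w$ that are
not twins, we fix such a pair and choose $v$. Both are then consumed, and we call the
step \emph{good}. Otherwise we choose any open vertex other than the exit. We
continue until no component is left. Let $q_K$ be the number of good steps.

\begin{lem}\label{cutting}
(a) There are at most $(Cv)^{C(q+m)}$ skeleta with $v$ vertices, $m$ legs and $q$
good steps. A two-legged skeleton other than the bubble has $q\ge1$.

(b) Take $q'$ good steps of $K$, and for each of them one of the forms
$r_v$, $r_w$, $r_v+r_w$. These forms are nonzero, and their rank modulo the momenta
of the legs is at least $q'/C-Cm_K$.
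\end{lem}

\begin{proof}
Each new component has at least three boundary edges, so it contains a vertex that
was already open. Consequently a step with $b=0$ consumes a cycle of length at least
three, and is good, unless $K$ is the bubble. Since the steps form a forest whose
leaves have $b=0$, the sum of $b$ over the steps with $b\ge2$ is $O(q+1)$.

(a) Call two adjacent open vertices that are not twins a \emph{good pair}. When a
component is created, at most four good pairs appear in it. If any does, the next
step in that component is good. So there are $O(q+m)$ good pairs in the whole
process.

Suppose that a step consumes $a$ good pairs. Its consumed vertices form at most
$\max(b,1)$ runs of consecutive vertices, and each vertex has at most one twin. Hence
$h\le2a+2\max(b,1)$. The steps with $a\ge1$ or $b\ne1$ therefore consume $O(q+m)$
vertices in total.

The other steps have $b=1$ and either $h=1$, or $h=2$ with two adjacent twins
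consumed. We call the latter \emph{rung steps}. Every vertex that is opened is
consumed, so $\sum(h-2b)=O(m)$. It follows that there are $O(q+m)$ steps with $h=b=1$.
Thus all but $O(q+m)$ vertices are consumed in rung steps.

A rung step replaces two twins by two new twins, adjacent to them. A maximal sequence
of such steps therefore adds the rungs of a ladder between two edges. So $K$ is
determined by a cubic graph with $O(q+m)$ vertices, together with the positions and
lengths of $O(q+m)$ ladders. This proves (a).

(b) If $r_v+r_w=0$, the two edges would form a cut. They would be the two legs, and
$v,w$ would be twins. So all the forms are nonzero. Discard the $O(m_K)$ steps for
which $v$ and $w$ were both open initially. We claim that each form is then chosen
$O(1)$ times, up to sign. This is clear for $r_v$ and $r_w$, which are momenta of
edges.

Consider $r_v+r_w$, where $w$ was opened after $v$, in a step with component $B$ and
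new momentum $p$. This step is determined by the form, since $p$ is the last variable
in it. By induction, the complement of a component in $K\cup\{\infty\}$ is connected:
the other pieces of a step form a path, attached to the old complement at a consumed
vertex. So $p$ and the momenta $r_\beta$ of the open vertices $\beta$ of $B$ satisfy
only the relation $\sum r_\beta=0$. Number the pieces of $B$ cyclically. If $w$ lies
in the $i$th piece, then
\[
r_v+r_w=\pm\Big(p+\sum_{\beta\in A}r_\beta\Big),
\]
where $A$ contains all open vertices of the earlier pieces and none of the later
ones. Every piece contains an open vertex of $B$. So equal forms can only come from
the same piece or from neighboring pieces, and each piece gives at most two choices of
$w$. This proves the claim.

The chosen edges $vw$ are disjoint. Contract each of them, and split the resulting
vertex again so that the edges carrying $r_v$ and $r_w$ lie on the same side. The new
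graph has the same space of flows, and all our forms are momenta of its edges. Lemma
\ref{rank}(a) concludes the proof.
\end{proof}

Fix a decomposition and a run of the algorithm for each graph. For a large constant
$C_0$, define
\[
\Gamma(G)=\sum_K(q_K-C_0m_K)_+,
\]
the sum running over the skeleta of $G$. Let $\vartheta=(CV)^{-C}$, with $C$ large. By
Lemma \ref{cutting}(a), the sum of $\vartheta^{(q_K-C_0m_K)_+}$ over skeleta with $v$
vertices is at most $(Cv)^{Cm_K}$. For $m_K=2$ this is at most $C^v$. There are at
most $C^V$ ways to choose the sizes and the pattern of insertions, and each graph comes
from at most $C^V$ diagrams. Therefore, summing over diagrams with given $V$ and $m$,
\begin{equation}\label{count}
\sum_G\vartheta^{\Gamma(G)}\le C^V(CV)^{Cm}.
\end{equation}

\subsection{An upper bound with a gain}
We localize the momentum of each line to $|k|\sim\kappa$, with $\kappa$ dyadic, by a
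smooth partition of unity whose lowest piece is a ball. The radius of this ball is
$\sim1/L$ if $d=3$, and $\sim1$ if $d\ge4$. On each piece,
\begin{equation}\label{damp}
e^{-\nu\tau|k|^2},\quad 0\le\tau\le2T,\quad\text{has Wiener norm $O(1)$ in $(k,\tau)$.}
\end{equation}
To see this, use the variables $k/\kappa$ and $\nu\kappa^2\tau$. The second is bounded
if $\kappa\lesssim1$, and otherwise the function decays exponentially in it.

\begin{prop}\label{gain}
We have $|\A_G|\le\fb\,\ell^{CV}T^{m-c\Gamma(G)}$. If $G$ is a fixed diagram with
$m=2$ that is not regular, then $\A_G=o(\fb)$, uniformly for root momenta with
$|k_x|\ge\kappa_0$.
\end{prop}

\begin{proof}
\textbf{Step 1.} (Time integration; compare \cite{DH1}.) By \eqref{damp}, at the cost of
$\ell^{CV}$, we may replace the damping by constant real shifts of the $\Omega_v$. Write
$1=e^{t_v/T}e^{-t_v/T}$, and note that the last factor has Wiener norm one on $[0,T]$. We
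are left with the integral over $\mathcal D$ of $\prod e^{z_vt_v}$, where
$z_v=i(\Omega_v+\mu_v)+1/T$.

Integrating from the leaves upwards gives $2^V$ terms. Each is at most
$C^V\prod_v|\sum_{w\in S_v}z_w|^{-1}$, where $S_v$ consists of $v$ and some of its
descendants. Such a product varies by a factor $C^V$ on a cube of side $1/T$ in the
variables $\Omega_v$. Its sum over the cubes with $|\Omega_v|\le\ell^C$ is at most
$(CT\ell)^V$, as one sees by summing from the roots downwards. Hence
\[
|\A_G|\le(\alpha T)^V\ell^{CV}\sup_{(\omega_v)}\mathcal M,\qquad
\mathcal M=\int\prod_v|k_{v,x}|\,\mathbf 1_{|\Omega_v-\omega_v|\le1/T}\,dp,
\]
where all momenta are at most $\ell^C$.

\textbf{Step 2.} (Three bounds for $\mathcal M$.) Let $\kappa=T^{-c_1}$, with $c_1$ small.
Call a good step \emph{degenerate} if one of $r_v,r_w,r_v+r_w$ has $x$-component smaller
than $\kappa$ in absolute value. Split the integral into $\ell^{CV}$ regions. In each of
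them we fix the degenerate steps, a small form for each of these, and for each line a
dyadic $\kappa_\fl\in[1/T,1]$ comparable to $|k_{\fl,x}|$ truncated to that interval. We
claim that each region contributes at most $T^{-n}\ell^{CV}\min(X_1,X_2,X_3)$, where
\[
X_1=T^m\prod_\fl\kappa_\fl^{1/3},\qquad X_2=\kappa^{r},\qquad
X_3=(\kappa^{-C}T^{-1/4})^{q''}\prod_\fl\kappa_\fl^{-2}.
\]
Here $r$ is the rank of the small forms modulo the root momenta, and $q''$ is the number of
nondegenerate good steps.

For $X_1$ and $X_2$, keep only the constraints at the pivots. Integrate $p_{j,\perp}$, from
the last pivot to the first, by Lemma \ref{one}. The weight $|k_{j,x}|$ cancels the
singularity, so each pivot gives $\ell^C/T$. What remains is the Lebesgue measure of a set
of $x$-components. Independent integer forms restrict this measure by the product of their
ranges. This gives $X_2$, and with Lemma \ref{rank}(b) it gives $X_1$.

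For $X_3$, use the coordinates of the cutting algorithm, treating each skeleton before the
ones inserted in it, and integrate in the reverse order. In a nondegenerate good step, keep
the constraints at $v$ and $w$. Lemma \ref{two} gives $\ell^C\kappa^{-C}T^{-5/4}$. In any
other step, keep the constraint at one consumed vertex $v$ other than the exit. Lemma
\ref{one} gives $\ell^C/(T\kappa_\fl)$, where $\fl$ is the line carrying $r_v$. A line is
used in this way at most once at each end and at most once for each of its insertions. By
\eqref{line}, the weights $|k_{v,x}|$ of its propagators cancel all but two of the factors
$\kappa_\fl^{-1}$. This proves the claim.

The forms from a skeleton involve only its own free momenta and those of its legs. So the
ranks in Lemma \ref{cutting}(b) add up, and $r+q''\ge c\Gamma(G)$. For small $c_1$ we get
$X_1^{3/4}X_2^{1/8}X_3^{1/8}\le T^{m-c\Gamma(G)}$, which is the first statement.

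\textbf{Step 3.} (A fixed diagram.) If $G$ is not regular, it has a good step, with pair
$v,w$. Consider the forms of all lines, and $r_v+r_w$. Each is either a nonzero multiple of
the root momentum or involves a free momentum. As for $X_2$, the region where one of them has
$x$-component below $\kappa$ contributes at most $T^{-n}\ell^{CV}\kappa$. As for $X_3$, the
complement contributes at most $T^{-n-1/4}\ell^{CV}\kappa^{-CV}$. Take $\kappa=T^{-c/V}$.
\end{proof}

\subsection{An upper bound without logarithms}
Let $\chi$ denote smooth radial functions that vanish near the origin and equal one outside the
unit ball. For $0<\eta<1$, put $\chi_\eta(k,p)=\chi(k_x/\eta)\chi(g/\eta^2)$.

\begin{prop}\label{logfree}
We have $|\A_G|\le C^V\fb\,E\,\omega_G$, where $\omega_G\ge1$ depends on the root momenta but
not on the times or the modulations, and has the following properties.
\begin{enumerate}
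\item[(a)] If $m=2$, $G$ is not modulated, and the root momentum is $k\neq0$, then
$\omega_G\le1+|k|^{-1}$.
\item[(b)] For unmarked $G$, the sum of $\sup\omega_G$ over the lattice values of the
$\perp$-components of the root momenta, of size at most $\ell^6$, is at most
$L^{(d-1)(m-1)}\ell^{Cm}$. The supremum is over their $x$-components.
\end{enumerate}
Moreover, let $G$ be fixed, unmarked and unmodulated, with $m=2$ and $|k_x|\ge\kappa_0$.
Inserting $\prod_j\chi_\eta(k_j,p_j)$ in \eqref{amp} changes $\A_G/\fb$ by a quantity that
tends to zero with $\eta$, uniformly for large $L$.
\end{prop}

We will use the following operation. Suppose that $F_1,\dots,F_r$ are sums of functions of
separate groups of variables. By Fourier inversion, $\Phi(F_1,\dots,F_r)$ is a superposition of
products of unimodular functions of the groups, and the total mass is the Wiener norm of $\Phi$.
We call this \emph{separating} the factor. It applies to $\tilde n(k_e)$, to the cutoffs and, by
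\eqref{damp}, to the damping, at cost $O(1)$ each. Factors that depend only on times disappear
when we take absolute values.

There are at most $C^V$ possible assignments of the numbers $\max(\kappa_\fl,1)$ to the lines.
Indeed, going up the trees, the scales of the children of $v$ leave $O(s_v)$ choices for the
scale of $k_v$, and Lemma \ref{trees} applies. For the same reason, we may lose any fixed power
of $s_v$ at each vertex.

\begin{proof}[Proof for $d\ge4$]
Freeze the times of the non-pivots, and all momentum coordinates except the second, third and
fourth. Keep the restrictions $|p_{j,i}|\lesssim s_j$ on each coordinate. Since
$\Lambda=k_x^3+k_x\sum_{i\ge2}k_i^2$, after separation the momentum integral is a unimodular
factor times $\widehat F_2(t)\widehat F_3(t)\widehat F_4(t)$. Here $t\in\R^n$ is the vector of
pivot times, and $F_i$ is the image of a density of modulus at most one under a triangular map
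\[
(p_{j,i})_j\longmapsto\big(k_{j,x}(p_{j,i}-c_j)^2+c_j'\big)_j .
\]
The numbers $c_j,c_j'$ depend only on earlier variables. In one variable, the image of an
interval of length $O(s_j)$ has $L^{3/2}$ norm $O((s_j/|k_{j,x}|)^{1/3})$. By Minkowski's
inequality these bounds multiply. The inequalities of H\"older and Hausdorff--Young now give
\[
\int_{\R^n}|\widehat F_2\widehat F_3\widehat F_4|\,dt\le C^n\prod_j\frac{s_j}{|k_{j,x}|}.
\]
The weights of the pivots cancel the denominators. The frozen momenta have volume $C^V$. Lemma
\ref{trees} bounds the weights and the time integrals of the non-pivots by $C^VT^{V-n}E$. So we
may take $\omega_G=1$.

For the last statement, note that the functions $\chi_\eta$ can be separated. The region
$|k_{j,x}|\le\eta$ has measure $O(\eta)$ in the frozen variables. Where $|k_{j,x}|\gtrsim\eta$
and $|g_j|\le\eta^2$, the variable $p_{j,2}$ is confined to an interval of length $O(\eta)$. Both
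cases gain a power of $\eta$.
\end{proof}

\begin{proof}[Proof for $d=3$]
We assume until Step 7 that $G$ is not modulated.

\textbf{Step 1.} (Types of pivots.) Fix the scales of all lines, and write $\kappa_v$ for the
scale of $k_v$. A pivot is \emph{tiny} if $\kappa_j$ is the lowest scale. At every other pivot,
insert dyadic cutoffs to $|k_{j,x}|\sim\kappa_j^x\lesssim\kappa_j$ and $|g_j|\sim\gamma_j$.

Let $C_1$ be large. The pivot is \emph{steep} if $\kappa_j\ge C_1s_j$. In that case
$\gamma_j\sim\kappa_j^2$, because $\partial_x\Lambda(k)\ge|k|^2$. Otherwise all momenta at $j$
are $O(s_j)$, and we put
\[
\Xi_j=C_1\,s_j\max(1,1/\kappa_j^x)\cdot s_{j'}\max(1,\kappa_{j'}).
\]
Here $j'$ is the parent of $j$; the factors involving $j'$ are omitted if the parent is not a
pivot. Such a pivot is \emph{flagged} if $\gamma_j\le\Xi_j^{-A}$, and \emph{ordinary} otherwise.
The constant $A$ is large, and the exponents $C$ below do not depend on it. By \eqref{euler}, a
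flagged pivot is nonresonant: $|\Omega_j|\gtrsim\Xi_j^{-3}$.

\textbf{Step 2.} (Integration of the flagged times.) Freeze the times of the non-pivots and the
tiny pivots. Go through the flagged vertices in any order. If $t_j$ has not yet been identified
with another time, integrate it. The integrand is an exponential in $t_j$. So we obtain the factor
\[
\big(i\Omega_j-\nu(|p_j|^2+|k_j-p_j|^2-|k_j|^2)\big)^{-1}
\]
and $O(1)$ boundary terms, in each of which $t_j$ equals a constant or the time of a neighbor. On
the support, this factor has Wiener norm at most $\Xi_j^C$ in $(k_j,p_j)$.

Consider one of the resulting $C^V$ terms. The pivots that share an unfrozen time form a
\emph{cluster}. A cluster is a subtree, each of its edges has a flagged end, and a flagged vertex
never forms a cluster by itself. In each cluster, select a vertex with no child in the cluster and
call it \emph{active}. All other pivots that are not tiny are \emph{free}.

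Reorder the coordinates by moving those of each cluster to the position of its top vertex, with
parents before children and the active one last. Each $k_j$ still depends only on earlier
coordinates. The phase $\sum\Omega_j$ of a cluster involves no coordinate after the active one, and
it involves the active one only through its own $\Omega_j$.

\textbf{Step 3.} (Averaging over the axes.) Let $(x,y,z)$ be coordinates obtained by rotating the
$\perp$-plane through an angle $\theta$. Put $x=a+b$ and $y=\sqrt3(a-b)$. Then
\begin{equation}\label{split}
\Lambda=(4a^3+az^2)+(4b^3+bz^2).
\end{equation}
So, with the $z$-coordinates frozen, each phase splits as $\Omega^a+\Omega^b$. All components of $k_j$
and $g_j$ are likewise sums of a function of the $a$'s and a function of the $b$'s. The derivative
$g_a=\partial_{p_a}\Omega^a$ involves no $b$, and it is affine in $p_a$ with slope $24k_a$. The same
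holds with $a$ and $b$ exchanged. Moreover,
\[
g_ag_b=g_x^2-3g_y^2,\qquad 4k_ak_b=k_x^2-\tfrac13k_y^2 .
\]

For each $\beta>0$ there is a function $W_\beta(v,\theta)$, $v\in\R^3\setminus0$, with two properties.
It is a polynomial in $e^{2i\theta}$ with constant term one. And it equals
$(v_x^2-\beta v_y^2)/|v|^2$ times a smooth function, homogeneous of degree zero in $v$. Indeed, where
$\beta|v_\perp|^2\le v_x^2/2$ we may take $W_\beta=1$. Where $|v_\perp|\gtrsim|v|$, identify $v_\perp$
with a complex number $\zeta$, so that $2v_y=\zeta e^{-i\theta}+\bar\zeta e^{i\theta}$, and take
\[
W_\beta=-\frac{4e^{2i\theta}(v_x^2-\beta v_y^2)}{\beta\zeta^2}.
\]
A partition of unity in $v/|v|$, independent of $\theta$, joins the two definitions. It follows that
\[
1=\frac1{2\pi}\int_0^{2\pi}\prod_{j\text{ not tiny}}W_3(g_j,\theta)\,W_{1/3}(k_j,\theta)\,d\theta .
\]
We insert this identity and fix $\theta$. Each pivot that is not tiny now carries the factor
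\begin{equation}\label{vanish}
\frac{k_{j,a}\,g_{j,a}}{\kappa_j\gamma_j}\cdot\frac{k_{j,b}\,g_{j,b}}{\kappa_j\gamma_j}
\end{equation}
times a function of $(k_j,g_j)$ whose Wiener norm on the support is $O(1)$.

\textbf{Step 4.} (Cauchy--Schwarz.) Freeze the $z$-coordinates. The following restrictions hold on the
support, and we keep them as indicator functions:
\[
|p_{j,a}|\lesssim s_j,\quad |k_{j,a}|\lesssim\kappa_j,\quad|g_{j,a}|\lesssim\gamma_j,
\qquad |p_{j,z}|\lesssim s_j,\quad|k_{\fl,z}|\lesssim\kappa_\fl ,
\]
together with the analogues for $b$. We also keep \eqref{vanish}, and we separate everything else. The
weight $k_{v,x}$ costs $\kappa_v$ at a non-pivot, $1/L$ at a tiny pivot, and $\kappa_j^x$ at any other
pivot. Each integration in Step 2 costs $\Xi_j^C$.

The momentum integral becomes $\widehat F_a(t)\widehat F_b(t)$, where $t$ is the vector of cluster times.
Here $F_a$ is the image of the $a$-amplitude under the map given by the $a$-parts of the cluster phases,
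and similarly for $F_b$. By Plancherel's theorem, the integral over $t$ is at most
$C^n\|F_a\|_2\|F_b\|_2$.

Fix the earlier variables. The $j$th factor of the $a$-amplitude has mass $O(\mathfrak m_j)$ in $p_{j,a}$,
where $\mathfrak m_j=\min(\gamma_j/\kappa_j,s_j)$, because $g_{j,a}$ has slope $24k_{j,a}$. For a tiny pivot
take $\mathfrak m_j=s_j$. If $j$ is active, the image of this factor under the cluster phase has density
$O(1/\gamma_j)$, because $g_{j,a}$ in \eqref{vanish} cancels the Jacobian. Integrating from the last variable
to the first, and using $\|F\|_2^2\le\|F\|_1\|F\|_\infty$, we obtain
\[
\|F_a\|_2\|F_b\|_2\le C^n\prod_{j\text{ active}}\frac{\mathfrak m_j}{\gamma_j}
\prod_{j\text{ not active}}\mathfrak m_j^2 .
\]
Including the weights, and the frozen time of a tiny pivot, the costs of the pivots are
\begin{equation}\label{cost}
\text{tiny: } \frac TL\,s_j^2,\qquad
\text{active: } \kappa^x_j\min\Big(\frac1{\kappa_j},\frac{s_j}{\gamma_j}\Big),\qquad
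\text{free: } \kappa_j^x\min\Big(\frac{\gamma_j}{\kappa_j},s_j\Big)^2,
\end{equation}
apart from the factors $\Xi_j^C$.

\textbf{Step 5.} (A gain at each flagged pivot.) A free flagged pivot costs at most $\Xi_j^C\gamma_j^2$. Now
let $j$ be flagged and active. Its parent $j'$ belongs to its cluster and is free. If $j'$ is flagged and
$\gamma_{j'}\le\gamma_j$, the gain $\gamma_{j'}^2\le\gamma_{j'}\gamma_j$ serves both vertices.

Otherwise we modify Step 4. We use $k_j$, which is $p_{j'}$ or $k_{j'}-p_{j'}$, as a coordinate in place of
$p_{j'}$, and we freeze it. On the support $|H_{k_j}u_j|\lesssim\gamma_j$. Multiplying by the adjugate matrix
gives
\[
|u_{j,z}|\,|\det H_{k_j}|\lesssim s_j^2\gamma_j,\qquad\text{where }\det H_k=8k_x(3k_x^2-|k_\perp|^2).
\]
This is a condition on frozen variables only, so we may keep it. It implies that
$|u_{j,z}|\le\gamma_j^{1/2}$ or $|\det H_{k_j}|\lesssim s_j^2\gamma_j^{1/2}$. The determinant is a cubic in
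$k_x$ with leading coefficient $24$. Hence the integral over the $a$- and $b$-components of $k_j$, which
replaces $\mathfrak m_{j'}^2$, is at most
\[
\Xi_j^C\big(\gamma_j^{1/6}+\mathbf 1_{|u_{j,z}|\le\gamma_j^{1/2}}\big).
\]

We now integrate in the $z$-coordinates. The forms $u_{j,z}$ are triangular, so the indicator functions just
obtained restrict the measure by $\prod\gamma_j^{1/2}$. Call a line \emph{low} if $\kappa_\fl\le1$, and apply
Lemma \ref{rank}(b) to the low lines. Their restrictions reduce the measure by $\prod_F\kappa_\fl$. By the
Cauchy--Schwarz inequality, we gain $\gamma_j^{1/4}$ for each indicator function, and also the factor
\begin{equation}\label{lowgain}
\prod_{\fl\text{ low}}\kappa_\fl^{1/6}\cdot\omega^*,\qquad
\omega^*=\prod_{\fl\in F'}\kappa_\fl^{-1}\mathbf 1_{|f_\fl|\lesssim V\kappa_\fl}.
\end{equation}
If $j'$ is flagged in this second case, then $\gamma_j<\gamma_{j'}$, and again the gain serves both vertices.

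Every flagged pivot has thus gained a fixed power of $\gamma_j$. Since $\gamma_j\le\Xi_j^{-A}$, this absorbs all
powers of $\Xi_j$. Up to a total factor $C^V$, we may therefore replace \eqref{cost} by
\begin{equation}\label{cost2}
\text{tiny: }1,\qquad\text{flagged: }\gamma_j^c,\qquad\text{steep: }\kappa_j^x/\kappa_j^2,\qquad
\text{ordinary: }\kappa_j^x/\kappa_j .
\end{equation}
Only a free steep pivot $j$ needs comment, as it costs an additional $\kappa_j^2$. It has a flagged neighbor
$i$. If $i$ is its child, then $\kappa_j\le\Xi_i$. If $i$ is its parent, then $\kappa_j\lesssim s_i$. In both
cases the loss is absorbed.

\textbf{Step 6.} (Summation.) Sum \eqref{cost2} over $\kappa^x_j$ and $\gamma_j$. A flagged pivot gives
$O(s_j)$, and a steep pivot gives $O(1/\kappa_j)$. An ordinary pivot has $O(\log\Xi_j)$ values of $\gamma_j$,
and gives
\[
O\Big(\log\big(2s_js_{j'}\max(1,\kappa_{j'})\big)+\log^+(1/\kappa_j)\Big).
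\]
If $j'$ is steep, its factor $1/\kappa_{j'}$ absorbs $\log\kappa_{j'}$; otherwise $\kappa_{j'}\lesssim s_{j'}$.
The result is at most $C^V\prod_j(1+\log^+(1/\kappa_j))$.

Fix the set of low lines and the scales of the others. Let $P_\fl$ be the number of propagators on $\fl$. The
sum over the scale of a low line, using \eqref{lowgain}, is at most
\[
\sum_{\kappa\le1}\kappa^{1/6}\big(1+\log(1/\kappa)\big)^{P_\fl}\le C^{P_\fl+1}P_\fl! .
\]
By \eqref{line}, $P_\fl!\le C^{P_\fl}\prod_eN_e$. Here $e$ runs over the propagators of $\fl$ that are not first
in their chain, and $N_e$ is the number of leaves below $e$. The upper end $w$ of such an edge is not a pivot,
since $k_e$ is determined before $w$ is reached. For every non-pivot $w$ we have
\[
\kappa_w\prod_{e}N_e\lesssim s_w\tilde N_w,
\]
the product being over these edges directly below $w$. Indeed, the small child has $N_e=s_w$. The other child has
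$N_e\le N_w$, and if it lies on a low line then $\kappa_w\lesssim s_w$. So Lemma \ref{trees} bounds the factorials,
the weights of the non-pivots and their time integrals by $C^VT^{V-n}E$.

We have proved the estimate with $\omega_G$ equal to one plus a weighted average of the functions $\omega^*$. If
$m=2$, then $F'$ has at most one element, with $f_\fl=\pm k$. So $\omega^*\lesssim1+V/|k|$, and (a) follows after
moving a factor $CV$ into $C^V$. For (b), keep only the third component of each $f_\fl$ in \eqref{lowgain}. These
are independent integer forms, and $\kappa_\fl\gtrsim1/L$. So each indicator function reduces the normalized number
of lattice points by $\ell^C\kappa_\fl$. This proves (b).

\textbf{Step 7.} (Modulations and cutoffs.) A modulation only affects Step 2. We never flag a modulated pivot. If it
is neither tiny nor steep, we treat it as ordinary when $\gamma_j>\kappa_j/T$; there are $O(\ell)$ such scales. When
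$\gamma_j\le\kappa_j/T$, we freeze its time and treat it as free. It then costs
$T\kappa_j^x(\gamma_j/\kappa_j)^2$, which sums to $O(s_j)$. The total loss is $(C\ell)^m$, which we include in
$\omega_G$.

Finally, for fixed $G$ with $m=2$ and $|k|\ge\kappa_0$, we have bounded the dyadic pieces of $\A_G/\fb$ by the terms
of a convergent series that does not depend on $L$. The function $1-\prod_j\chi_\eta(k_j,p_j)$ can be separated at
bounded cost. It vanishes unless some pivot is tiny or has $\min(\kappa_j^x,\gamma_j)\lesssim\eta$. So it selects a
tail of that series.
\end{proof}

\subsection{Summation over diagrams}
If $\Gamma(G)\ge2m/c$, take the geometric mean of the bounds in Propositions \ref{gain} and \ref{logfree}, giving
weight $1/\log\ell$ to the first. The factor $\ell^{CV}$ becomes $e^{CV}$. The gain is at least
$T^{-c\Gamma/(2\log\ell)}\le\vartheta^\Gamma$, because $T\ge L^\varepsilon$ and $V\le\ell^5$. If $\Gamma(G)<2m/c$, use
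Proposition \ref{logfree} alone. In both cases,
\begin{equation}\label{final}
|\A_G|\le C^V(CV)^{Cm}\,\fb\,E\,\omega_G\,\vartheta^{\Gamma(G)} .
\end{equation}
For $m=2$ without modulations, marked or not, \eqref{count} now gives
\begin{equation}\label{tworoots}
\sum_G|\A_G|\le(C\rho)^{V/2}E\,(1+|k|^{-1}).
\end{equation}
This proves Proposition \ref{variance}. For unmarked diagrams with any number of roots, we obtain
\begin{equation}\label{manyroots}
\sum_G\ \sum_{\perp}\ \sup|\A_G|\le L^{(d-1)(m-1)}\,\ell^{Cm}(C\rho)^{V/2}\,T^{(m-2)/2}.
\end{equation}
The inner sum is over the $\perp$-components of the root momenta. The supremum is over their $x$-components, the
observation times and the modulations.

\subsection{Estimates of the random operator}
We prove Proposition \ref{operator}. We may assume $j\ge1$ and $k\ne0$. Let $R=\ell^{C_*}$, where $C_*\ge6$ is fixed
below in terms of the exponent in \eqref{manyroots}. The kernel $K_j$ vanishes unless $|k-k'|\le Dj(N+1)$. Also,
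\begin{equation}\label{weight}
\sigma(t)|k|-\sigma(s)|k'|\le2|k-k'|-\frac{t-s}T\max(|k|,|k'|).
\end{equation}

\textbf{Case 1: $|k|\le R$.} The kernel is a sum over trees with a marked leaf of momentum $k'$. Let $K_{j,r}$ be the
part with $r\ge j$ branching vertices. It vanishes unless $|k-k'|\le Dr$. Sum $\E|K_{j,r}|^2$ over the momentum of the
marked leaf, against a bump centered at $k_0=k'$. The result is a sum of marked diagrams with $V=2r$. So
\eqref{tworoots} gives
\[
\E|K_{j,r}|^2\le2L\,(C\rho)^re^{2|k'|(t-s)/T}.
\]
We multiply by the weight, use \eqref{weight}, and sum over $r\ge j$ by Minkowski's inequality.

\textbf{Case 2: $|k|>R$.} Let $\beta=|k|/T$. Expand the profile of $U_p$ in a Fourier series on $[0,T]$, with
coefficients $\widehat U_p(\mu)$, $\mu\in2\pi\Z/T$. We keep only $|\mu|\le e^{\ell^6}$. This changes the weighted kernel
by $O(e^{-\ell^5})$ in mean square. Indeed, the profiles are $C^1$ in time, each occurs under a time integral, and the
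trivial bounds for the polynomials involved are $e^{O(\ell^5)}$.

The profile $\phi$ of $U^{(r)}_p$ solves $\dot\phi+\nu|p|^2\phi=F$, where $F$ is the integrand at the top vertex. For
$\mu\ne0$ this gives
\[
\widehat\phi(\mu)=\frac1{T(i\mu+\nu|p|^2)}\Big(\int_0^Te^{-i\mu t}F(t)\,dt+\phi(0)-\phi(T)\Big),
\]
while $\widehat\phi(0)$ is an average over observation times. So the cumulants of the $\widehat U_p(\mu)$ are given by
modulated diagrams, with a factor $O(\langle T\mu\rangle^{-1})$ for each root. The sum of this factor over $\mu$ is
$O(\ell^6)$.

Put $k_0=k$ and $k_i=k_{i-1}-p_i$; in this case no diagram is marked. All $|k_i|$ are comparable to $|k|$. The time
integrals in $K_j$ form a convolution of exponentials. Hence $e^{-\beta(t-s)}K_j$ is a sum, over the $p_i$ and $\mu_i$
with $k_j=k'$, of the terms
\[
(2i\alpha L^{-d/2})^j\prod_{i=1}^jk_{i-1,x}\widehat U_{p_i}(\mu_i)\int_\R
\frac{e^{i\omega(t-s)}\,d\omega}{2\pi\prod_{i=0}^j\big(i(\omega-\Theta_i)+\beta+\nu|k_i|^2\big)},
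\]
multiplied by deterministic factors of modulus at most one. Here
$\Theta_i=\Lambda(k_i)+\sum_{l\le i}(\Lambda(p_l)+\mu_l)$. The range $|\omega|>e^{\ell^7}$ is negligible. On the rest,
the factor with $i=0$ has integral $O(\ell^7)$, so we may fix $\omega$ and drop that factor.

The derivative of $\Theta_i$ in $p_{i,x}$ is $\partial_x\Lambda(p_i)-\partial_x\Lambda(k_i)\le-c|k|^2$. Therefore
\begin{equation}\label{fast}
\frac1L\sum_{p_{i,x}}\frac1{|\omega-\Theta_i|+\beta}\lesssim\frac\ell{|k|^2}+\frac1{L\beta}
\le\frac{\epsilon_*}{\beta T},\qquad\epsilon_*=\frac\ell R+\frac TL .
\end{equation}

Now sum the weighted second moment over $k'$. It contains $2j$ random factors, which we order along the first copy of the
kernel and then along the second. Expand their expectation in cumulants. The means vanish, so we get a sum over at most
$\ell^{Cj}$ partitions into blocks of size $m\ge2$. In each block the last momentum is determined by the others.

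Bound each cumulant by its supremum over the $x$-components. Sum the free $x$-components, from the last to the first, by
\eqref{fast}, and bound the remaining denominators by $1/\beta$. Then sum the $\perp$-components by \eqref{manyroots}. The
weight $e^{2|k-k'|}$ in \eqref{weight} costs $C^{V+m}$ per diagram, so the sum over $V$ converges. A block of size $m$
contributes at most
\[
\ell^{Cm}(\alpha L^{-d/2}|k|)^m\cdot L^{-d(m-2)/2}T^{(m-2)/2}\cdot
L^{d(m-1)}\Big(\frac{\epsilon_*}{\beta T}\Big)^{m-1}\frac1\beta
=\ell^{Cm}\rho^{m/2}\epsilon_*^{m-1}.
\]
Since $m-1\ge m/2$, the total is at most $(\ell^C\epsilon_*)^j$. Here $C$ does not depend on $C_*$, and
$T/L\le L^{-\varepsilon}$. So the total is at most $4^{-j}$ when $C_*$ is large. \qed

\subsection{The limit of the leading terms}\label{sec.limit}
We prove Proposition \ref{limit}. By Proposition \ref{gain}, only regular diagrams with $j$ bubbles contribute. The first
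vertex reached in each bubble is its pivot, and the edge above it is a leg of the bubble. By Proposition \ref{logfree}, we
may insert $\chi_\eta(k,p)$ in each bubble, where $k$ is the momentum of its legs and $p,k-p$ are those of its inner lines.
We let $L\to\infty$ first and $\eta\to0$ afterwards.

The two vertices of the $i$th bubble have opposite phases $\pm\Omega_i$. Let $\tau_i$ be the difference of their times. On
the support of the cutoffs, the triangular map $(p_i)\mapsto(\Omega_i)$ is a submersion. So the momentum integral decreases
rapidly in $(\tau_i)$, uniformly in the other parameters. Rescale the remaining time of each bubble by $T$ and apply dominated
convergence. In the limit, the two vertices of each bubble are simultaneous on the scale $T$. Let $n^{(j)}_\eta(s,k)$ be the
resulting limit of the sum of the $\rho^{-j}\A_G$, with $s=t/T$.

There are two kinds of bubbles. In a \emph{gain} bubble, both legs are edges above its vertices. The sum over its $\tau_i$
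runs over $\R$ and gives $2\pi\delta(\Omega)$. Each inner line, with its insertions, is a regular diagram observed at the
time of the bubble. There are two pairings, and the weights give $k_x^2$.

In a \emph{loss} bubble, one inner line is a descending chain from one vertex to the other. Insertions on this chain are
confined to a time interval of length $|\tau_i|$, so they vanish in the limit. The other inner line, of momentum $p$, is a
regular diagram observed at the time of the bubble. There are four arrangements of the children, and the weights give
$-k_x(k_x-p_x)$. The time integral is $\int_0^\infty e^{\pm i\tau\Omega}d\tau$, with opposite signs on the two chains of the
root line. These two integrals add up to $2\pi\delta(\Omega)$.

Consider the latest bubble on the root line, at time $s'$. If it is a gain bubble, it is the only bubble on that line, by
\eqref{line}. It contributes
\[
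4\pi k_x^2\int\chi_\eta\,n^{(i)}_\eta(s',p)\,n_\eta^{(i')}(s',k-p)\,\delta(\Omega)\,dp,\qquad i+i'=j-1 .
\]
If it is a loss bubble, removing it leaves an arbitrary regular diagram observed at time $s'$. The two chains together
contribute
\[
-8\pi k_x\,n_\eta^{(i')}(s',k)\int\chi_\eta\,(k_x-p_x)\,n^{(i)}_\eta(s',p)\,\delta(\Omega)\,dp .
\]
The damping between the times $s'$ and $s$ is $e^{-2\nu T(s-s')|k|^2}$. Thus the $n^{(j)}_\eta$ satisfy \eqref{rec}, with
$\chi_\eta$ inserted in $\K$.

By Lemma \ref{one}, these functions are bounded uniformly in $\eta$, and they have fixed compact supports. The same lemma
shows that the set where $|p_x|$ or $|k_x-p_x|$ is below $\kappa$ has measure $O(\kappa)$ for $|k_x|\delta(\Omega)dp$, on
bounded sets. By \eqref{euler}, $\chi_\eta=1$ on bounded parts of the resonant surface when $|k_x|\ge\kappa_0$ and $\eta$ is
small. Induction on $j$ shows that $n^{(j)}_\eta\to n^{(j)}$, uniformly on $|k_x|\ge\kappa_0$, for every $\kappa_0>0$. \qed

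\appendix

\section{Measure estimates}
Let $R\ge1$ and $|r|,|r'|\le R$. Put
\[
F_1(p)=\Lambda(p)+\Lambda(r-p),\qquad F_2(p)=\Lambda(p+r')-\Lambda(p).
\]
Up to signs and constants, these are the phases of two vertices joined by an edge of momentum $p$, into which the momenta
$r$ and $r'$ enter.

\begin{lem}\label{one}
For fixed $p_x$ and $\omega$, the set of $p_\perp$ in a ball of radius $R$ with $|F_1-\omega|\le1/T$ has measure
$O\big(R^{d-1}\min(1,(T|r_x|)^{-1})\big)$.
\end{lem}

\begin{proof}
We have $F_1=r_x|p_\perp-c|^2+c'$. Each two-dimensional slice of the set lies in an annulus of area $O(1/(T|r_x|))$.
\end{proof}

\begin{lem}\label{two}
Let $0<\kappa\le1$ and $\min(|r_x|,|r'_x|,|r_x+r'_x|)\ge\kappa$. For all $\omega_1,\omega_2$, the set of $|p|\le R$ with
$|F_i-\omega_i|\le1/T$ for $i=1,2$ has measure $O((R/\kappa)^CT^{-5/4})$.
\end{lem}

\begin{proof}
Let $F_3=F_1/r_x-F_2/r'_x$ and $w=r/r_x-r'/r'_x$. The Hessian of $F_3$ is $H_w$, and $w_x=0$. So
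$F_3=A(p_x)\cdot p_\perp+B(p_x)$ with $A$ and $B$ affine. On our set, $F_3$ is within $2/(\kappa T)$ of a constant $\omega_3$.

We have $\|H_w\|\gtrsim|w|$ and $\nabla F_3(r/2)=-H_{r'}(r+r')/(2r_x')$. Also $r+r'=r_xw+(r_x+r'_x)r'/r'_x$ and
$|H_{r'}r'|=2|\nabla\Lambda(r')|\ge2|r'|^2$. Hence
\[
|\nabla F_3(r/2)|\ge\kappa-CR^2|w|/\kappa .
\]
It follows that some nonconstant coefficient of $F_3$ is at least $c(\kappa/R)^C$ in absolute value.

If $|A(p_x)|\ge T^{-1/4}$, then $p_\perp$ lies in a slab of width $O(\kappa^{-1}T^{-3/4})$. Each line parallel to the slab
meets $\{|F_1-\omega_1|\le1/T\}$ in length $O((\kappa T)^{-1/2})$. This gives the bound in that case.

If $|A(p_x)|<T^{-1/4}$, then also $|B(p_x)-\omega_3|\lesssim(R/\kappa)T^{-1/4}$. By the lower bound on the coefficients, these
$p_x$ have measure $O((R/\kappa)^CT^{-1/4})$. Lemma \ref{one} completes the proof.
\end{proof}

\section{The kinetic equation}

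\begin{lem}\label{kinetic}
For $s\le1$ we have $\|n^{(j)}(s)\|_{3/2}\le C^{j+1}$. If $\rho$ is small, then $n(t)=\sum_j\rho^jn^{(j)}(t/T)$ is the unique
solution of \eqref{WKE} on $[0,T]$ that is bounded in $\|\cdot\|_{3/2}$.
\end{lem}

\begin{proof}
Apply Lemma \ref{one} on unit cubes and let $T\to\infty$. This gives
$|k_x|\int\langle p\rangle^{-d-1}\delta(\Omega)\,dp\le C$. The measure $\delta(\Omega)dp$ is invariant under $p\mapsto k-p$. So
$\K$ loses at most one power of $\langle k\rangle$, and
\[
\|\K(f,h)\|_\sigma\le\frac C{\sigma'-\sigma}\|f\|_{\sigma'}\|h\|_{\sigma'},\qquad1\le\sigma<\sigma'\le2 .
\]
Use this in \eqref{rec} with $\sigma'-\sigma=(2-\sigma)/(j+1)$. By induction, for $1\le\sigma<2$,
\[
\|n^{(j)}(s)\|_\sigma\le\frac{\|\nin\|_2}{(j+1)^2}\Big(\frac{Cs}{2-\sigma}\Big)^j .
\]
So the series converges, and it solves \eqref{WKE} because $4\pi\rho=T/\Tk$.

For uniqueness, iterate $j$ times the linear integral equation for the difference of two solutions, lowering $\sigma$ by
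$1/(2j)$ each time. The norm $\|\cdot\|_1$ of the difference is at most $C'(C's)^j$, where $C'$ depends on the two solutions.
So the difference vanishes for small $s$, and the argument can be repeated.
\end{proof}

\end{document}
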